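\documentclass[11pt]{article}
\usepackage{latexsym,amsfonts,amsmath,amssymb}

\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lmma}[dfn]{Lemma}
\newtheorem{crlre}[dfn]{Corollary}
\newtheorem{xmpl}[dfn]{Example}
\newtheorem{rmrk}[dfn]{Remark}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IT}{\mathbb{T}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\cla}{{\cal A}}
\newcommand{\clb}{{\cal B}}
\newcommand{\clc}{{\cal C}}
\newcommand{\cle}{{\cal E}}
\newcommand{\clf}{{\cal F}}
\newcommand{\clq}{{\cal Q}}
\newcommand{\clr}{{\cal R}}
\newcommand{\cls}{{\cal S}}
\newcommand{\clv}{{\cal V}}
\newcommand{\ot}{\otimes}
\newcommand{\id}{{\rm id}}
\newcommand{\tJ}{{\widetilde J}}
\newcommand{\cW}{\overline{W}}
\newcommand{\pf}{\noindent{\it Proof :}\\}
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}

\begin{center}
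{\large\bf Quantum Symmetry Groups of Topological Manifolds\\ and of Their Deformations}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that a compact quantum group acting faithfully on a compact connected topological manifold is a classical compact Lie group. The action is only assumed to be continuous. A compact quantum group acting faithfully and ergodically on an arbitrary compact connected space is also shown to be classical, which answers a question of Huang. We deduce that every compact quantum group which acts faithfully on a Rieffel deformation of a compact connected topological manifold, and contains the deforming torus action, is the deformation of a compact Lie group of homeomorphisms. For such manifolds this removes the assumptions of smoothness, isometry and faithfulness of the Haar state from the deformation theorem of Bhowmick and Goswami.
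\end{abstract}

\section{Introduction}

The quantum isometry group $QISO(\cla)$ of a spectral triple, introduced by Goswami in \cite{G1}, is universal among the compact quantum groups which act on the underlying $C^*$-algebra $\cla$ and preserve the eigenspaces of the Laplacian. Bhowmick and Goswami proved in \cite{BG} that it commutes with Rieffel deformation by a torus action,
$$QISO(\cla_J)\cong QISO(\cla)_\tJ,$$
provided that the Haar state of $QISO(\cla)$ is faithful and the Laplacian satisfies some regularity conditions. To use this formula one has to know $QISO(\cla)$. They found it to be commutative for the spheres and the two-torus, and asked whether any compact connected manifold behaves differently.

Both parts of their work have been developed since. The deformation formula was extended to dual unitary cocycles by Goswami and Joardar \cite{GJ1} and to monoidal equivalences by De Sadeleer \cite{DS}. The question was answered in the negative by Goswami and Joardar \cite{GJ2}. Goswami \cite{G2} then proved that a compact quantum group with a faithful {\it smooth} action on a compact connected smooth manifold is commutative. Chirvasitu and Goswami \cite{CG} weakened the smoothness condition and treated isometries of the geodesic distance. These rigidity results all depend on a differentiable structure respected by the action. For continuous actions, Huang \cite{H1} showed that quantum permutation groups act faithfully on some connected spaces, such as a wedge of intervals, and asked whether a noncommutative compact quantum group can act faithfully and ergodically on a connected space. Freslon, Taipe and Wang \cite{FTW} classified the actions of the free orthogonal easy quantum groups on compact spaces, and recorded the general rigidity problem as unsolved.

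Our aim is to treat arbitrary continuous actions. Let $X$ be a compact metrizable space with a dense open subset which is a connected topological manifold. We prove that every compact quantum group acting faithfully on $C(X)$ is of the form $C(G)$ for a compact Lie group $G$ (Theorem \ref{rigid}). We also answer Huang's question in the negative (Theorem \ref{ergodic}). These results lead to Theorem \ref{main}: for any continuous torus action on $X$ and any $J$, {\it every compact quantum group which acts faithfully on $C(X)_J$ and contains the torus action is $C(G)_\tJ$ for a compact Lie group $G$ of homeomorphisms of $X$.} No Laplacian occurs in this statement, and the faithfulness of the Haar state is a conclusion. The quantum isometry groups of torus invariant spectral triples on $C(X)_J$ are obtained as a special case. We add nothing to \cite{BG,GJ1,DS} when the algebra is not a deformation of a commutative one.

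Let us indicate the method and its sources. We attach to each point a commutative coideal subalgebra, as Etingof and Walton \cite{EW} do for semisimple Hopf algebras, and an orbit, as Huang does in \cite{H2}. The main new observation is Theorem \ref{sheets}: in an orthogonal representation of a compact quantum group, the vectors whose coideal is commutative form a finite union of linear subspaces. Its proof shows that certain derivatives commute, which is also the strategy of \cite{GJ2,G2}, but the differentiation takes place in the representation space and so costs no hypothesis. It yields a substitute for the slice theorem.

The remaining difficulty is of Hilbert--Smith type, and it cannot be avoided (Remark \ref{sharp}). The Hilbert--Smith conjecture is the subject of the recent preprint \cite{OAI} of OpenAI, and the case of Theorem \ref{rigid} in which the quantum group is already known to be commutative is due to that work. We need a statement about maps for which no group is available, and prove it in Section 3. From \cite{OAI} we take the plan of attaching signatures to summands of a direct image sheaf, and of using Serre's theorem on odd spheres to move the computation into a small open set. In place of the Witt groups of \cite{OAI} we use Novikov's signature of a codimension one class \cite{Nov}, with the flat coefficients employed by Gromov \cite{Gr} in his proof of the topological invariance of rational Pontryagin classes. No result of \cite{OAI} is assumed.

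We write $\ot$ for the minimal tensor product. For a compact quantum group $(\clq,\Delta)$, the canonical dense Hopf $*$-algebra is $\clq_0$, with counit $\epsilon$ and antipode $\kappa$, and the Haar state is $h$. An {\it action} on a unital $C^*$-algebra $\cla$ is a unital $*$-homomorphism $\alpha:\cla\to\cla\ot\clq$ such that $(\alpha\ot\id)\alpha=(\id\ot\Delta)\alpha$ and $\alpha(\cla)(1\ot\clq)$ has dense span. The spectral subspaces span a dense $*$-subalgebra $\cla_0$, on which $\alpha$ is a coaction of $\clq_0$ (see \cite{Po}). The action is {\it ergodic} if its fixed point algebra is $\IC1$. It is {\it faithful} if the coefficients of the comodule $\cla_0$ generate $\clq$ as a $C^*$-algebra or, equivalently, $\clq_0$ as an algebra. Manifolds are second countable, and have no boundary unless we say so.

\section{Orbits of a compact quantum group on a classical space}

In this section $X$ is a compact Hausdorff space and $\alpha$ is a faithful action of $\clq$ on $\cla=C(X)$. Commutativity of $\clq$ depends only on $\clq_0$. We therefore pass to the reduced quantum group and assume, here and in Section 4, that $h$ is faithful. For $x\in X$ put $\alpha_x=({\rm ev}_x\ot\id)\alpha$ and $\clq_x=\alpha_x(C(X))$.

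\subsection{Orthogonal representations}

A finite dimensional unitary representation $u=(u_{ij})$ will be called {\it orthogonal} if its entries are self-adjoint. Let $\IR^u$ be the Euclidean space of the same dimension, and put $u_i(z)=\sum_j z_ju_{ji}$ for $z\in\IR^u$. Then
\begin{equation}\label{basic}
\Delta(u_i(z))=\sum_k u_k(z)\ot u_{ki},\qquad \epsilon(u_i(z))=z_i,\qquad \sum_i u_i(z)u_i(w)=\langle z,w\rangle 1 .
\end{equation}
A {\it coordinate map} is a continuous map $\phi:X\to\IR^u$ such that $\alpha_x(\phi_i)=u_i(\phi(x))$ for all $x$ and $i$. If $\phi,\phi'$ are coordinate maps, so is $(\phi,\phi')$, and we say that it {\it extends} $\phi$. The following facts are well known (cf.\ \cite{H2}).

\begin{lmma}\label{coord}
The components of the coordinate maps span $\cla_0$, and $h$ is a trace.
\end{lmma}
\pf
The states $\mu_x=h\circ\alpha_x$ are invariant. If $f\in\cla_0$ and $\mu_x(\bar ff)=0$, then $\alpha_x(f)=0$ and so $f(x)=\epsilon(\alpha_x(f))=0$. Hence, on a finite dimensional self-adjoint subcomodule of $\cla_0$, some finite sum of the $\mu_x$ defines an invariant inner product. An orthonormal basis of real functions is then a coordinate map for an orthogonal representation $u$. The entries of these representations generate $\clq_0$ and satisfy $\kappa(u_{ij})=u_{ji}$. So $\kappa^2=\id$, and $h$ is a trace.
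\qed

For $K\subseteq\IR^u$ let $\clq_K$ be the unital $C^*$-algebra generated by the $u_i(z)$, $z\in K$. Call a vector $z$ {\it classical} if $\clq_z$ is commutative, and let $Z_u$ be the set of classical vectors. Every coordinate map takes its values in $Z_u$.

\begin{lmma}\label{arc}
If $\gamma$ is a real analytic map from an open interval into $Z_u$, then $u_i(\gamma(s))$ commutes with $u_k(\gamma(t))$ for all $i,k,s,t$.
\end{lmma}
\pf
Put $a_i(t)=u_i(\gamma(t))$. Since $a_k(t)$ commutes with $a_i(t)$, (\ref{basic}) gives
$$\sum_i a_i(s)a_k(t)a_i(t)=\langle\gamma(s),\gamma(t)\rangle a_k(t).$$
Differentiate in $t$ at $t=s$. As $\sum_i a_ia_ka_i'=a_k\sum_i a_ia_i'=\langle\gamma,\gamma'\rangle a_k$, we are left with $\sum_i a_ia_k'a_i=|\gamma|^2a_k'$. Together with $\sum_ia_i^2=|\gamma|^2$, this says that
$$\sum_i[a_i,[a_i,a_k']]=0 .$$
Since $h$ is a faithful trace, $[a,\,\cdot\,]$ is a symmetric operator for the inner product $h(x^*y)$ whenever $a$ is self-adjoint. Pairing with $a_k'$, we obtain $[a_i(t),a_k'(t)]=0$ for all $i,k,t$.

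Now fix $s$ and expand $a_i(s+t)=\sum_l a_{i,l}t^l$. We show by induction on $m$ that $[a_{i,0},a_{k,m}]=0$ for all $i,k$. This holds for $m=0$. For $m\geq1$, the coefficient of $t^{m-1}$ in the relation just proved gives
$$m[a_{i,0},a_{k,m}]=-\sum_{l=1}^{m-1}(m-l)[a_{i,l},a_{k,m-l}].$$
The right hand side commutes with $a_{i,0}$ by the induction hypothesis. Thus $[a_{i,0},[a_{i,0},a_{k,m}]]=0$, and symmetry gives $[a_{i,0},a_{k,m}]=0$. The lemma follows by analyticity.
\qed

\begin{thm}\label{sheets}
The set $Z_u$ is a finite union of linear subspaces $L$, and $\clq_L$ is commutative for each of them.
\end{thm}
\pf
The set $Z_u$ is defined by quadratic equations. Like every semialgebraic set, it is a finite union of real analytic images of open cubes (\cite[Proposition 2.9.10]{BCR}). Let $L$ be the span of one such image. By Lemma \ref{arc} and the linearity of $z\mapsto u_i(z)$, the algebra $\clq_L$ is commutative. In particular $L\subseteq Z_u$.
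\qed

The maximal ones among these subspaces will be called the {\it sheets} of $u$. Every linear subspace of $Z_u$ lies in a sheet.

\subsection{The structure of the orbits}

Let $\xi$ be either a point of $X$ or a classical vector. For a vector, let $\alpha_\xi$ be the joint functional calculus of the $u_i(\xi)$. In both cases $\mu_\xi=h\circ\alpha_\xi$ is a probability measure. Its support $O_\xi$ is the {\it orbit} of $\xi$, and $\alpha_\xi$ identifies $C(O_\xi)$ with $\clq_\xi$. One recovers $\xi$ from $\alpha_\xi$ by applying $\epsilon$ to the images of coordinates.

By a {\it coideal} we mean a unital $C^*$-subalgebra $\clb\subseteq\clq$ with $\Delta(\clb)\subseteq\clb\ot\clq$. Suppose that $\clb$ is commutative, with spectrum $\widehat\clb$. For $g\in\widehat\clb$ put $T_g=(g\ot\id)\Delta:\clb\to\clq$. This $*$-homomorphism preserves $h$, so it is injective, and $\Delta T_g=(T_g\ot\id)\Delta$. Its range is therefore a commutative coideal, denoted by $g\clb$. For a character $g'$ of $g\clb$ put $g'g=g'\circ T_g$, so that $T_{g'g}=T_{g'}T_g$. If $\clq_\xi\subseteq\clb$, let $g\xi$ be the point given by the character $g\circ\alpha_\xi$. It is jointly continuous in $g$ and $\xi$, and coassociativity gives
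\begin{equation}\label{rules}
\alpha_{g\xi}=T_g\alpha_\xi,\quad (g'g)\xi=g'(g\xi),\quad \mu_{g\xi}=\mu_\xi,\quad O_\xi=\widehat\clb\,\xi,\quad \phi(gx)=g\phi(x)
\end{equation}
for any coordinate map $\phi$. By (\ref{basic}), $z\mapsto gz$ is a linear isometry from the subspace $K_u(\clb)=\{z\in\IR^u:\clq_z\subseteq\clb\}$ into $Z_u$. If $\clb=\clq_K$, this isometry determines $g$.

\begin{lmma}\label{unit}
Let $L$ be a sheet. Some character $e$ of $\clq_L$ acts as the identity on $L$, and $gL$ is a sheet for every character $g$ of $\clq_L$. Moreover $\xi\in O_\xi$ for all $\xi$, so the orbits form partitions of $X$ and of $Z_u$.
\end{lmma}
\pf
Suppose that no character maps $L$ into $L$. Choose a polynomial $f$ which vanishes on all other sheets but not at some $z\in L$. Then $g(\alpha_z(f))=f(gz)=0$ for all $g$, so $\alpha_z(f)=0$. This contradicts $\epsilon(\alpha_z(f))=f(z)$. Thus $\{g:gL=L\}$ is a nonempty closed subsemigroup of the orthogonal group of $L$. It is therefore a subgroup, which provides $e$.

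For any $g$, the character $g^{-1}:=e\circ T_g^{-1}$ of $\clq_{gL}$ acts as the inverse isometry. If $L'$ is a sheet containing $gL$, extend $g^{-1}$ to a character of $\clq_{L'}$. It maps $L'$ onto a subspace of $Z_u$ containing $L$. By maximality $\dim L'=\dim L$, so $gL=L'$.

We now have $z=ez\in O_z$ for classical vectors. For $x\in X$ it follows that $\phi(x)\in O_{\phi(x)}=\phi(O_x)$ for every coordinate map $\phi$. Lemma \ref{coord} and compactness give $x\in O_x$.
\qed

If $\clq_\zeta\subseteq\clq_\xi$, the inclusion is dual to a surjection $q:O_\xi\to O_\zeta$ with $q(g\xi)=g\zeta$. We call $q$ an {\it orbit map}. It is injective exactly when $\clq_\zeta=\clq_\xi$, and the pair $(g\xi,g\zeta)$ defines the same map. Also $q(\xi)=\zeta$, because $g\xi=\xi$ forces $T_g=\id$ on $\clq_\xi$.

The trace preserving conditional expectation onto the weak closure of $\clq_\zeta$ is the orthogonal projection of $L^2(\clq,h)$ onto the closure of the subcomodule $\clq_\zeta\cap\clq_0$. It intertwines the regular representation, so it preserves every subcoalgebra of $\clq_0$ and maps $\clq_0$ onto $\clq_\zeta\cap\clq_0$. By continuity it restricts to $E_\zeta:\clq\to\clq_\zeta$, and $\Delta E_\zeta=(E_\zeta\ot\id)\Delta$. For an orbit map $q$ we obtain a conditional expectation $E_q:C(O_\xi)\to C(O_\zeta)$. It is characterized by $\mu_\zeta(c\,E_qf)=\mu_\xi((c\circ q)f)$, so it is independent of the base points and compatible with composition of orbit maps. The functional $f\mapsto(E_qf)(\zeta)$ is a probability measure $\nu$ on $q^{-1}(\zeta)$, the {\it fibre measure}.

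\begin{lmma}\label{average}
For $f\in C(O_\xi)$ we have
$$\alpha_\zeta(E_qf)=\int_{q^{-1}(\zeta)}\alpha_{\xi'}(f)\,d\nu(\xi').$$
If $\nu$ is a point mass, in particular if $q^{-1}(\zeta)$ is a single point, then $q$ is injective.
\end{lmma}
\pf
By (\ref{rules}), the element $\Delta\alpha_\xi(f)$ of $\clq_\xi\ot\clq\cong C(O_\xi,\clq)$ is the function $\xi'\mapsto\alpha_{\xi'}(f)$, and similarly for $\zeta$. Apply $\Delta E_\zeta=(E_\zeta\ot\id)\Delta$ to $\alpha_\xi(f)$ and evaluate at $\zeta$. If $\nu$ is concentrated at $\xi'$, the formula gives $\clq_{\xi'}=\clq_\zeta$.
\qed

A {\it block} is a coideal $\clb=\clq_K$, with $K$ a linear subspace of some $Z_u$, for which $g\mapsto g\clb$ is locally constant on $\widehat\clb$. By Lemma \ref{unit}, $\clq_L$ is a block for every sheet $L$. If $\clb$ is a block, so is each $g\clb$.

\begin{lmma}\label{block}
Let $\clb$ be a block. Then $G=G(\clb):=\{g:g\clb=\clb\}$ is a compact Lie group, and $\widehat\clb$ is a finite disjoint union of cosets $gG$. If $w$ is a vector with $\clq_w\subseteq\clb$, then $O_w$ is a compact analytic submanifold of pure dimension. Its component through $w$ is $G^0w$, where $G^0$ is the identity component of $G$. On each component, $\mu_w$ is a positive multiple of the Riemannian volume.
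\end{lmma}
\pf
We may take $K=K_u(\clb)$. As $K$ lies in a sheet, the characters $e$ and $g^{-1}$ exist as in Lemma \ref{unit}. Now $G=\{g:gK=K\}$ is a closed subgroup of the orthogonal group of $K$, and $g\clb=g'\clb$ if and only if $g'\in gG$. This proves the first assertion.

Consequently $O_w$ is the union of finitely many pieces $gG^0w$, all isometric to the compact connected analytic manifold $G^0w$. By analyticity, two different pieces meet in a set which is nowhere dense in both. Fix a piece $\Gamma$, and let $P\in\clb$ be the indicator function of the union of the cosets $gG^0$ with $gG^0w=\Gamma$. The value of $E_w(P)\in C(O_w)$ at $w'$ is an average of $P$ over $\{g:gw=w'\}$. It is $1$ if $w'$ lies in no piece but $\Gamma$, and $0$ if $w'\notin\Gamma$. By continuity it is $1$ on $\Gamma$ and $0$ on every other piece. So different pieces are disjoint.

Finally, $h$ defines a measure of full support on $\widehat\clb$, invariant under right multiplication by $G$. On each $gG^0$ it is a positive multiple of Haar measure, and $\mu_w$ is its image under $g\mapsto gw$.
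\qed

Applying this to the blocks $\clq_L$ we obtain the following.

\begin{crlre}\label{bundle}
(i) A sheet which meets a component of an orbit in $Z_u$ contains that component.\\
(ii) An orbit map between orbits of vectors is a surjective submersion of compact manifolds, hence a fibre bundle over each component. If the dimensions agree, it is a finite covering, and the fibre measures give positive mass to every point.
\end{crlre}

We can now answer the question of \cite{H1}.

\begin{thm}\label{ergodic}
If a compact quantum group $\clq$ acts faithfully and ergodically on a connected compact Hausdorff space $X$, then $\clq$ is commutative as a $C^*$-algebra.
\end{thm}
\pf
The function $x\mapsto\mu_x(f)$ is fixed by $\alpha$, hence constant. So $X$ is a single orbit. For each coordinate map $\phi$ the orbit $\phi(X)$ is connected, and lies in a sheet by Corollary \ref{bundle}. Hence the elements $\alpha_x(\phi_i)$ commute for all $x$ and $i$. Any two coordinate maps are parts of a single one, so $\clq$ is commutative by Lemma \ref{coord} and faithfulness.
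\qed

\section{A theorem of Newman type for maps with totally disconnected fibres}

This section is purely topological. All spaces are locally compact, separable and metrizable. We use sheaf cohomology, for which we refer to \cite{Br}, with real coefficients unless others are shown.

Let $p:N\to Y$ be a proper surjection with totally disconnected fibres $F_y$, and put $\cls=p_*\IR$. A section of $\cls$ over $U$ is a locally constant function on $p^{-1}(U)$, and the stalk $\cls_y$ consists of the locally constant functions on $F_y$. The higher direct images under $p$ vanish. Hence $H^*(U;\cls\ot\clv)=H^*(p^{-1}U;p^*\clv)$ for any local system $\clv$ of finite rank on an open set $U$. The same holds with compact supports, compatibly with products.

\begin{dfn}\label{filtered}
The map $p$ is {\rm filtered} if each $F_y$ carries a probability measure $\nu_y$ of full support and subspaces $\IR1=\clf_{0,y}\subseteq\clf_{1,y}\subseteq\cdots$ with union $\cls_y$, such that for each $j$:\\
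(F1) $\sup_y\dim\clf_{j,y}<\infty$;\\
(F2) if a local section of $\cls$ lies in $\clf_{j,y}$ (respectively, is orthogonal to $\clf_{j,y}$ in $L^2(\nu_y)$) at a point $y$, then the same is true at all nearby points.
\end{dfn}

By (F2), the orthogonal projections onto the $\clf_{j,y}$ define an endomorphism $P_j$ of the sheaf $\cls$. Its image $\clf_j$ is an orthogonal summand for the pairing $(a,b)\mapsto P_0(ab)$ with values in $\clf_0=\IR$. We record three consequences.

First, orthonormal germs stay orthonormal nearby. So, near a point where $\dim\clf_{j,y}$ attains its maximum $r$ over some open set, $\clf_j$ is isometric to the constant sheaf $\IR^r$.

Second, if $N'\subseteq N$ is open and closed, so is $p(N')=\{P_0(1_{N'})>0\}$. The map $N'\to p(N')$ is filtered, with the restricted functions and the normalized restricted measures. Indeed, to check (F2) one extends a germ to a germ of $\clf_j$ in the first case, and by zero in the second.

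Third, a filtered map stays filtered when it is restricted over an open subset of $Y$ or multiplied by $\id_\IR$. Since the open and closed subsets of the sets $p^{-1}(U)$ form a base of $N$, a filtered map is open.

From now on $p$ is filtered and $N$ is a connected oriented $n$-manifold. Until Theorem \ref{newman} we also assume that
\begin{equation}\label{star}
p^*:H^n_c(Y)\to H^n_c(N)=\IR\quad\mbox{is nonzero.}
\end{equation}
As $P_0$ is a left inverse of $p^*$, this means that $p^*$ is an isomorphism and $P_0$ is the identity on $H^n_c(N)$. For $U\subseteq Y$ open, let $\int:H^n_c(U)\to\IR$ be pull-back followed by integration over $N$. After multiplying $N$ and $Y$ by a Euclidean space, we may assume that $n=2k+1$ with $k\geq2$ even.

By Atiyah \cite{At} and Meyer \cite{Me}, there is a closed oriented surface $\Sigma$ with a real symplectic local system for which the symmetric cup product form on the first cohomology has nonzero signature. Let $B=\Sigma^k$, and let $\clv$ be the exterior tensor product of $k$ copies of this system. It has a nondegenerate symmetric form, and by the K\"unneth formula $H^k(B;\clv)$ has a nonzero signature $s$. Since $\Sigma\times\IR$ embeds in $\IR^3$, induction gives an embedding of $B\times\IR$ as an open subset of $\IR^n$, which we fix.

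Let $\clf$ be $\cls$ or one of the $\clf_j$, and let $f:Y^+\to S^n=\IR^n\cup\{\infty\}$ be a based map from the one-point compactification. On $U_f=f^{-1}(B\times\IR)$ write $f=(f_B,t)$, and put
$$K=t^{-1}(0),\qquad \cle=\clf\ot f_B^*\clv .$$
The set $K$ is compact, and $\cle$ has a symmetric pairing into $\IR$, which we use in all cup products. For an open set $U$ with $K\subseteq U\subseteq U_f$ we have:

\smallskip\noindent
(a) if $a\in H^{k+1}_c(U;\cle)$ and $\int ac=0$ for all $c\in H^k(U;\cle)$, then $a=0$;\\
(b) the image $I_U$ of $H^k(U;\cle)$ in $H^k(K;\cle)$ is finite dimensional.

\smallskip\noindent
For $\clf=\cls$, (a) is Poincar\'e duality on the manifold $p^{-1}U$, since inserting $P_0$ does not change the integral. Statement (b) holds because $p^{-1}U$ is a Euclidean neighbourhood retract, so that the inclusion of the compact set $p^{-1}K$ factors through a finite polyhedron. Both statements pass to the orthogonal summands $\clf_j$.

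Put $U_\pm=U\cap\{\pm t\geq0\}$. This closed cover gives, for any coefficients, an exact sequence
$$H^i_c(U_-)\oplus H^i_c(U_+)\longrightarrow H^i(K)\stackrel{\delta}{\longrightarrow}H^{i+1}_c(U).$$
The formula $b(a,a')=\int\delta(aa')$ defines a symmetric form on $H^k(K;\cle)$, which does not depend on $U$. The next lemma is a version, for these coefficients, of a lemma of Novikov \cite{Nov}.

\begin{lmma}\label{sign}
The signature $\sigma_\clf(f)$ of $b$ on $I_U$ is independent of $U$, and depends only on the based homotopy class of $f$.
\end{lmma}
\pf
It suffices to compare $U$ with $U'\subseteq U$. Shrinking one side at a time, we may assume by symmetry that $U'_-=U_-$. For a subspace $I$ of a finite dimensional space with a symmetric form, degenerate or not, the signature of the whole space is the sum of those of $I$ and $I^\perp$. So we need only show that $b(a,a')=0$ when $a,a'\in I_{U'}$ are orthogonal to $I_U$.

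For $c\in H^k(U;\cle)$ we have $\int\delta(a)c=b(a,c|_K)=0$. By (a), $\delta(a)=0$ in $H^{k+1}_c(U;\cle)$. Thus $a=a_-+a_+$, where $a_\pm$ comes from $H^k_c(U_\pm;\cle)$. Likewise $a'=a'_-+a'_+$. If two classes extend over the same half $U_\pm$, one of them with compact support, then their product is killed by $\delta$, so they are orthogonal. Both $a'$ and $a_+=a-a_-$ extend over $U'_-=U_-$. Therefore
$$b(a,a')=b(a_-,a')+b(a_+,a'_-)+b(a_+,a'_+)=0 .$$

For homotopy invariance it is enough to compare $f$ with a uniformly close map $f'$. The set $U=f^{-1}(B\times(-1,1))$ is then admissible for both. On it $|t-t'|<1/2$, and $f_B$ is homotopic to $f'_B$, so the two sheaves $\cle$ are isometric. Now $\sigma_\clf(f)$ is the signature of the finite rank form $(c,c')\mapsto\int\delta(1)cc'$ on $H^k(U;\cle)$. Up to a fixed sign, $\delta(1)\in H^1_c(U)$ is the coboundary of the indicator function of $\{t>0\}$, regarded as a locally constant function outside a compact subset of $U$. Since $t$ and $t'$ have the same sign outside the compact set $\{|t|\leq1/2\}$, this class is the same for $f$ and $f'$.
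\qed

Let $\iota$ be the orientation class of $S^n$, and put $\deg f=\int f^*\iota$.

\begin{lmma}\label{degree}
There is a constant $c(\clf)$ such that $\sigma_\clf(f)=c(\clf)\deg f$ whenever $\deg f>0$. For every nonempty open $U\subseteq Y$ there is a map $f$ of positive degree with $f^{-1}(\IR^n)\subseteq U$.
\end{lmma}
\pf
A based map $q:S^n\to S^n$ of degree $l>0$ is homotopic to one assembled from $l$ maps $q_i$ of degree one with disjoint sets $q_i^{-1}(\IR^n)$. The signature is additive over disjoint open sets, so Lemma \ref{sign} gives $\sigma_\clf(qf)=l\,\sigma_\clf(f)$.

As $n$ is odd, $\pi_i(S^n)$ is finite for $i>n$, by Serre's theorem \cite{Se}. Hence the mapping telescope of self-maps of $S^n$ of degrees $1,2,3,\ldots$ is a $K(\IQ,n)$. It represents \v Cech cohomology on compact spaces, and a map or homotopy from a compact space lands in a finite part of it. For a based compact space $Z$ we conclude two things. Every class in $H^n(Z;\IQ)$ has a positive multiple of the form $f^*\iota$. Two maps $Z\to S^n$ with the same class $f^*\iota$ become homotopic after composition with some $q$ of positive degree.

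By (\ref{star}), a class in $H^n(Y^+;\IQ)=H^n_c(Y;\IQ)$ is determined by its integral. Let $f,f'$ have positive degrees $l,l'$, and compose them with maps of degrees $l',l$ respectively. The second statement gives $l'\sigma_\clf(f)=l\,\sigma_\clf(f')$, which proves the first assertion.

Finally, $H^n_c(U;\cls)\to H^n_c(N)$ is onto and commutes with $P_0$. So $\int$ is nonzero on $H^n_c(U)=H^n_c(U;\IQ)\ot\IR$. Realize a multiple of a rational class of positive integral by a map $U^+\to S^n$, and extend this map by $\infty$.
\qed

\begin{lmma}\label{count}
Under the assumption (\ref{star}), there is an integer $m$ such that every fibre has at most $m$ points, and the fibres over a dense subset of $Y$ have exactly $m$.
\end{lmma}
\pf
The number $\sigma_\cls(f)$ is the signature attached to $f\circ p$ and the filtered map $\id_N$. The constant of Lemma \ref{degree} for $\id_N$ is $\pm s$, as one sees by collapsing the complement of a chart. So $c(\cls)=\pm s\neq0$.

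Fix $f$ of positive degree. Since cohomology of the compact space $K$ commutes with direct limits of sheaves, $P_j$ is the identity on the finite dimensional space $I_{U_f}$ of $\cls$ for all $j\geq j_0$, say. This space is then also the space $I_{U_f}$ of $\clf_j$. Hence $c(\clf_j)=c(\cls)$ for $j\geq j_0$.

Let $j\geq j_0$, let $U$ be a nonempty open set, and put $r=\max_{y\in U}\dim\clf_{j,y}$. On some nonempty open $U'\subseteq U$, the sheaf $\clf_j$ is an orthogonal sum of $r$ copies of $\clf_0$. Using a map $f$ of positive degree with $f^{-1}(\IR^n)\subseteq U'$, we get
$$r\,c(\clf_0)=c(\clf_j)=c(\cls)\neq0 .$$
Thus $r$ is an integer $m$ independent of $j$ and $U$. Since $\cls_y=\bigcup_j\clf_{j,y}$, the largest fibre over any nonempty open set has exactly $m$ points.
\qed

\begin{thm}\label{newman}
Let $p:N\to Y$ be a filtered map, where $N$ is a connected orientable manifold.\\
(i) $p$ is injective on some nonempty open subset of $N$.\\
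(ii) If the fibres over a nonempty open subset of $Y$ are single points, then $p$ is injective.
\end{thm}
\pf
(ii) If $U$ is such a subset, then $H^n_c(U)=H^n_c(p^{-1}U)$ maps onto $H^n_c(N)$. So (\ref{star}) holds, and $m=1$ in Lemma \ref{count}.

(i) As $H^n_c(N)=\varinjlim H^n_c(Y;\clf_j)$, some $P_j$ is the identity on $H^n_c(N)$. It follows that $H^n_c(U;\clf_j)\neq0$ for every nonempty open $U$. Since $p$ is open, $Y$ is locally connected, and we can choose a connected $U$ on which $\clf_j$ is constant. Then $H^n_c(U)\neq0$. This group injects into $H^n_c(p^{-1}U)$, so it maps nontrivially to $H^n_c(N')$ for some component $N'$ of $p^{-1}U$. The map $N'\to U$ is onto, is filtered, and satisfies (\ref{star}). Take a fibre of this map with the maximal number $m$ of points, and surround its points by disjoint open sets. By openness each nearby fibre meets all $m$ of them, hence meets each exactly once.
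\qed

\section{Computation for topological manifolds}

We return to the notation of Section 2. Assume now that $X$ is metrizable and has a dense open subset $M$ which is a connected $n$-manifold. The continuous map $\pi(x)=\mu_x$, from $X$ to its space of probability measures, has the orbits as its fibres. A union of orbits will be called {\it invariant}. Every neighbourhood of an orbit contains an invariant open one.

\subsection{Slices}

A {\it slice map} is a continuous map $\rho:X_\rho\to O$, from an invariant open subset of $X$ to an orbit of classical vectors, which is an orbit map on each orbit. Thus $\clq_{\rho(x)}\subseteq\clq_x$ and $\rho(gx)=g\rho(x)$.

\begin{lmma}\label{slice}
(i) Let $x_0\in X$, let $\phi$ be a coordinate map, and let $r$ be the nearest point retraction onto $O=O_{\phi(x_0)}$. Then $\rho=r\circ\phi$ is a slice map on an invariant neighbourhood of $O_{x_0}$, and $\clq_{\rho(x)}\subseteq\clq_{\phi(x)}$.\\
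(ii) For this $\rho$, let $x\in X_\rho$ and let $\psi$ extend $\phi$. Suppose that the orbit map $q:O'=O_{\psi(x)}\to O$ sending $\psi(x)$ to $\rho(x)$ is a covering. Then there is a slice map $\eta$ into $O'$, defined near $O_x$, such that $\eta=\psi$ on $O_x$ and $q\circ\eta=\rho$.
\end{lmma}
\pf
(i) By Corollary \ref{bundle}(i) there is $\varepsilon>0$ such that $r$ is defined within distance $\varepsilon$ of $O$, and any sheet coming within $\varepsilon$ of a component of $O$ contains it. Let $z$ lie in a sheet $L$, with ${\rm dist}(z,O)<\varepsilon$. Then $r(z)\in L$, and for a character $g$ of $\clq_L$,
$${\rm dist}(gz,O)\leq|gz-g\,r(z)|={\rm dist}(z,O).$$
The reverse inequality follows from $z\in O_{gz}$. So $r(gz)=g\,r(z)$. Testing on characters, we find $u_i(r(z))=\alpha_z(r_i)\in\clq_z$, which proves (i).

(ii) Near $O'$ let $\tilde q$ be the projection onto the $\phi$-coordinates followed by $r$. It extends $q$. Choose $\varepsilon'>0$ so that $q$ is injective on sets of diameter at most $2\varepsilon'$, and any sheet coming within $\varepsilon'$ of a component of $O'$ contains it. For $z$ close enough to $O'$ there is exactly one $\theta(z)\in O'$ with $|\theta(z)-z|<\varepsilon'$ and $q(\theta(z))=\tilde q(z)$, and $\theta$ is continuous. If $z$ lies in a sheet $L$, so does $\theta(z)$. For a character $g$ of $\clq_L$, the point $g\,\theta(z)$ has both properties which characterize $\theta(gz)$. As in (i), $\eta=\theta\circ\psi$ is a slice map.
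\qed

Put $z_0=\phi(x_0)$, let $D\subseteq O$ be an open disc around $z_0$ (a point, if $\dim O=0$), and write
\begin{equation}\label{NS}
N=\rho^{-1}(D),\qquad S=\rho^{-1}(z_0),\qquad p=(\pi,\rho):N\to\pi(X_\rho)\times D .
\end{equation}
The open set $N$ can be put inside any given neighbourhood of $x_0$. Indeed, by compactness $\phi$ can be extended until $\phi^{-1}(\phi(x_0))$ lies in the interior of that neighbourhood, and it then suffices to shrink $X_\rho$ and $D$.

\begin{lmma}\label{dim}
The numbers $\dim O_{\phi(x)}$, for all $x$ and $\phi$, have a maximum $d\leq n$. It is attained with $x\in M$.
\end{lmma}
\pf
By Lemma \ref{slice}(i) and Corollary \ref{bundle}(ii), $\dim O_{\phi(x')}\geq\dim O_{\phi(x)}$ for $x'$ near $x$. So we need only consider $x\in M$. Take successive extensions $\phi=\phi^1,\phi^2,\ldots$ which together separate points. Then $O_x=\varprojlim O_{\phi^l(x)}$, and the connecting maps are fibre bundles. A disc around $\phi(x)$ in $O_{\phi(x)}$ therefore lifts to a continuous injection into $X$ passing through $x$. Its dimension is at most $n$, by invariance of domain.
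\qed

\begin{lmma}\label{isfiltered}
If $\dim O=d$, the map $p$ in (\ref{NS}) is filtered.
\end{lmma}
\pf
For $x\in X_\rho$ and $\psi$ extending $\phi$, the orbit map $q:O_{\psi(x)}\to O$ is a finite covering, by the maximality of $d$. Hence $D$ has a unique lift to $O_x$ through each $x\in S$, and these lifts define a bijection $\Lambda:S\times D\to N$. To see that it is continuous, fix $\psi$ and a sheet $L$ meeting $\psi(S)$. Then $\clq_{z_0}\subseteq\clq_L$. By Lemma \ref{block} there is a continuous $s_L:D\to G(\clq_L)$ with $s_L(w)z_0=w$ and $s_L(z_0)=e$. Uniqueness of lifts gives $\psi(\Lambda(x,w))=s_L(w)\psi(x)$ whenever $\psi(x)\in L$. The sets $S\cap\psi^{-1}(L)$ form a finite closed cover of $S$, so $\psi\circ\Lambda$ is continuous. Thus $\Lambda$ is continuous. As $p\circ\Lambda=\pi\times\id$ is proper, $\Lambda$ is a homeomorphism. It remains to prove that $\pi:S\to\pi(X_\rho)$ is filtered.

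Let $F_y=O_x\cap S$ be a fibre. It is the inverse limit of the finite sets $\psi(F_y)=q^{-1}(z_0)$. Let $\nu_y$ be the fibre measure of $\rho|_{O_x}$ at $z_0$. Its image under each $\psi$ is the fibre measure of $q$, so it has full support by Corollary \ref{bundle}(ii).

Since $\clq$ is separable, $\clq_0$ is the union of an increasing sequence of finite dimensional self-adjoint subcoalgebras $\clq_{(j)}$, with $\clq_{(0)}=\IC1$. For any orbit let $C_j(O_\xi)$ be the space of real functions $f$ with $\alpha_\xi(f)\in\clq_{(j)}$. By (\ref{rules}) it does not depend on the base point. These spaces are preserved by pull-back along orbit maps and by their conditional expectations. Put $\clf_{j,y}=C_j(O_x)|_{F_y}$, so that (F1) holds. Using spectral projections one sees that $\bigcup_jC_j(O_x)$ consists of the restrictions of the real elements of $\cla_0$, that is, of the real polynomials in coordinate maps. On $F_y$ these give exactly the locally constant functions.

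To prove (F2), let $f$ be locally constant near $F_y$ in $S$. Choose $\psi$ so that $f=\bar f\circ\psi$ on $F_y$, for a function $\bar f$ on $\Phi=q^{-1}(z_0)\subseteq O'=O_{\psi(x)}$. Take $\eta$ from Lemma \ref{slice}(ii). It maps $S\cap X_\eta$ continuously to the finite set $\Phi$, so $f=\bar f\circ\eta$ on all fibres $F_{y'}=O_{x'}\cap S$ near $F_y$. Let $\nu$ be the fibre measure on $\Phi$. On $O_{x'}$ we have $E_\rho=E_qE_\eta$, whence
$$\int_{F_{y'}}a\,(c\circ\eta)\,d\nu_{y'}=\int_\Phi(E_\eta a)\,c\,d\nu\qquad(a\in C(O_{x'}),\ c\in C(O')).$$
So composition with $\eta$ is an isometry $L^2(\nu)\to L^2(\nu_{y'})$ which sends $V=C_j(O')|_\Phi$ into $\clf_{j,y'}$ and $V^\perp$ into $\clf_{j,y'}^\perp$. Consequently $f|_{F_{y'}}$ lies in $\clf_{j,y'}$ if and only if $\bar f\in V$, and is orthogonal to it if and only if $\bar f\in V^\perp$. Neither condition depends on $y'$.
\qed

\subsection{Regular points and commutativity}

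Call $x\in X$ {\it regular} if it lies in the domain of a slice map which has a $d$-dimensional target and is injective on each orbit. The regular points form an invariant open set.

\begin{lmma}\label{regular}
In the setting of Lemma \ref{isfiltered}, a point of $N$ near which $p$ is injective is regular. In particular, regular points exist.
\end{lmma}
\pf
Let $p$ be injective on an open set $\Omega\ni x$. Choose $\psi$ extending $\phi$ with $\psi^{-1}(\psi(x))\subseteq\Omega$, and take $\eta$ from Lemma \ref{slice}(ii). After shrinking its domain we have $\eta^{-1}(\psi(x))\subseteq\Omega$. Two points of this set on the same orbit have the same image under $p$, so they coincide. By Lemma \ref{average}, $\eta$ is injective on each orbit.

By Lemma \ref{dim} we can arrange that $\dim O=d$ and that $N$ lies in a chart of $M$. Theorem \ref{newman}(i), applied to a component of $N$, then gives the last assertion.
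\qed

For a regular point $x$, let $\clb_x$ be the $C^*$-algebra generated by the $\clq_{x'}$, where $x'$ runs over the component of $x$ in $O_x$.

\begin{lmma}\label{Bx}
The algebra $\clb_x$ is a block, and it is a locally constant function of the regular point $x$. We have $g\clb_x=\clb_{gx}$ for every character $g$ of $\clb_x$. If $x,x'$ are regular and $\clq_x=\clq_{x'}$, then $\clb_x=\clb_{x'}$.
\end{lmma}
\pf
Let $\eta$ be a slice map as in the definition of regularity, and let $\Gamma$ be the component of $\eta(x)$ in its target. Since $\clq_{x'}=\clq_{\eta(x')}$ on $X_\eta$, we have $\clb_x=\clq_\Gamma$, which is locally constant in $x$. The span of $\Gamma$ lies in a sheet. A character $g$ maps $\Gamma$ isometrically into the target, hence onto the component of $\eta(gx)$. So $g\clb_x=\clb_{gx}$, and this is locally constant in $g$. Finally, if $\clq_x=\clq_{x'}$, the orbit map $gx\mapsto gx'$ is a homeomorphism taking $x$ to $x'$, and $\clq_{gx}=\clq_{gx'}$ for every character $g$ of $\clq_x$.
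\qed

We come to the main result of this section. We shall use Newman's theorem \cite{Ne}: a periodic homeomorphism of a connected manifold which is the identity on a nonempty open set is the identity.

\begin{thm}\label{rigid}
Let $X$ be a compact metrizable space with a dense open subset which is a connected topological manifold. If a compact quantum group $\clq$ acts faithfully on $C(X)$, then $\clq\cong C(G)$ for a compact Lie group $G$ of homeomorphisms of $X$.
\end{thm}
\pf
Let $\clb$ be the block of some regular point, let $G=G(\clb)$, and let $W$ be the nonempty open set of regular points $x$ with $\clb_x=\clb$. By continuity $\clq_x\subseteq\clb$ for all $x\in\cW$. It suffices to show that $\cW=X$, for then $\clq=\clb$ by faithfulness, and $\widehat\clq=G$.

Each $g\in\widehat\clb$ maps $\cW$ homeomorphically onto $g\cW=\overline{gW}$, and $gW$ is the set of regular points with block $g\clb$. So the sets $gW$ are open, and $gW\cap g'W=\emptyset$ unless $gG=g'G$.

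Suppose that $\cW\neq X$. Since $M$ is dense and connected, it meets the topological boundary $\partial\cW$. For $\clq_\xi\subseteq\clb$ put $H_\xi=\{g\in\widehat\clb:g\xi=\xi\}$. This set meets each coset $gG$ in the empty set or in one coset of the closed subgroup $G\cap H_\xi$. As $G$ is a compact Lie group, the sets $H_\xi$ satisfy the descending chain condition. Choose $x_0\in M\cap\partial\cW$ for which $H=H_{x_0}$ is minimal. Then choose the data (\ref{NS}) at $x_0$, with $\phi$ so large that $H_{z_0}=H$, and with $N$ inside a chart of $M$. Let $N_0$ be the component of $x_0$ in $N$. For $x\in S\cap\cW$ we have
\begin{equation}\label{stab}
H_x\subseteq H,\qquad O_x\cap S=Hx .
\end{equation}
If $x\in S\cap\partial\cW$, minimality gives $H_x=H$. Then $O_x\cap S=\{x\}$, so $\rho$ is injective on $O_x$ by Lemma \ref{average}.

For $g\in H$ we have $\clq_{z_0}\subseteq g\clb$. By Lemma \ref{block} there is a continuous map $s_g:D\to G(g\clb)$ with $s_g(w)z_0=w$ and $s_g(z_0)=e$. We take $s_g=s_e$ for $g\in H\cap G$. The map
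$$\Lambda_g:(S\cap\cW)\times D\to N\cap g\cW,\qquad\Lambda_g(x,w)=s_g(w)gx,$$
is a homeomorphism. If $\Lambda_e(x,w)\in N_0$, then $x\in N_0$ because $D$ is connected. In particular $W\cap S\cap N_0\neq\emptyset$.

Put $\tau_g=\Lambda_g\Lambda_e^{-1}:N\cap\cW\to N\cap g\cW$. It preserves $\pi$ and $\rho$, maps $N\cap W$ into $gW$, and agrees with $g$ on $S\cap\cW$. By invariance of domain it maps $N\cap\partial\cW$ onto $N\cap\partial(g\cW)$. Moreover, it fixes $N\cap\partial\cW$ pointwise. Indeed, if $s_e(w)x\in\partial\cW$, then $x\in\partial\cW$, again by invariance of domain, and so $\rho$ is injective on the orbit of this point.

On $H\cap G$ the map $g\mapsto\tau_g$ is a homomorphism. If $g\in H\cap G$ has finite order, extend $\tau_g$ by the identity to a periodic homeomorphism of $N$. It fixes $x_0$ and is the identity on the nonempty open set $N_0\setminus\cW$. By Newman's theorem it is the identity on $N_0$. Elements of finite order are dense in a compact Lie group, so
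\begin{equation}\label{fix}
H\cap G\ \mbox{ fixes }\ S\cap\cW\cap N_0\ \mbox{ pointwise.}
\end{equation}
We now distinguish two cases.

\smallskip
{\it Case 1: $H\subseteq G$.} By (\ref{stab}), (\ref{fix}) and Lemma \ref{average}, $\rho$ is injective on every orbit which meets $\cW\cap N_0$. Taking a regular orbit shows that $\dim O=d$. So $p:N_0\to p(N_0)$ is filtered, by Lemma \ref{isfiltered}. Its fibres over the nonempty open set $p(W\cap N_0)$ are single points. By Theorem \ref{newman}(ii) it is injective, and by Lemma \ref{regular} the point $x_0$ is regular. Since $\clb_x$ is locally constant, $x_0\in W$. This contradicts $x_0\in\partial\cW$.

\smallskip
{\it Case 2: there is $g\in H\setminus G$.} The open sets $W$ and $gW$ are disjoint, so neither of $\cW$, $g\cW$ meets the interior of the other. Within $N$ they meet exactly along their common boundary, which $\tau_g$ fixes. We thus get a continuous involution of $N$ by taking $\tau_g$ on $\cW$, $\tau_g^{-1}$ on $g\cW$, and the identity elsewhere. It fixes $x_0$ and moves the points of $W\cap N_0$. By Newman's theorem, $N_0\subseteq\cW\cup g\cW$.

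For any $g'\in H$ the open set $g'W$ meets $N_0$, so it meets $W\cup gW$. Therefore $H=(H\cap G)\cup g(H\cap G)$. Take $x\in W\cap S\cap N_0$. By (\ref{stab}) and (\ref{fix}), $O_x\cap S$ consists of the two points $x$ and $gx$. Lemma \ref{average} gives
$$\alpha_{z_0}(E_\rho f)=\lambda\,\alpha_x(f)+(1-\lambda)\,\alpha_{gx}(f)\qquad(f\in C(O_x)),$$
where $0<\lambda<1$ because $\rho$ is not injective on $O_x$. Since $\clq_{z_0}\subseteq\clq_x\cap\clq_{gx}$, it follows that $\clq_x=\clq_{gx}$. By Lemma \ref{Bx} we get $\clb=g\clb$, contradicting $g\notin G$.
\qed

\begin{rmrk}\label{sharp}
{\rm The wedge of intervals in \cite{H1} shows that it is not enough to assume $X$ connected instead of $M$. Some input of Hilbert--Smith type is also unavoidable, even for commutativity alone. Suppose that the $p$-adic integers, with dual group $\Gamma$, acted faithfully on $\IR^n$ and trivially outside a ball. Placing this action in two disjoint balls of $S^n$ would grade a dense subalgebra of $C(S^n)$ by the free product $\Gamma*\Gamma$, and give a faithful action of the noncommutative quantum group $C^*(\Gamma*\Gamma)$.}
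\end{rmrk}

\section{Quantum symmetry groups of deformed manifolds}

Let $\beta$ be a continuous action of $\IT^m$ on a compact Hausdorff space $X$, and let $J$ be a real skew-symmetric $m\times m$ matrix. We recall what is needed about the Rieffel deformation $C(X)_J$ (see \cite{Ri}). It carries the action $\beta$, and has the same weight spaces as $C(X)$, with the same involution and the same norm on each weight space. If $a,b$ have weights $k,l\in\IZ^m$, then
$$a\times_Jb=\chi(k,l)\,ab,\qquad\chi(k,l)=e^{-2\pi i\,k\cdot Jl}.$$
In both algebras the weight spaces have dense span, and the projections onto them are contractive. Hence a subspace spanned by weight vectors is dense in $C(X)$ if and only if it is dense in $C(X)_J$.

Let $\varpi:\clq_0\to C(\IT^m)_0$ be a morphism of Hopf $*$-algebras. The left and right translations by $\IT^m$ give a bigrading of $\clq_0$. For $a,b$ of bidegrees $(k,l)$ and $(k',l')$, put
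$$a\odot b=\overline{\chi(k,k')}\,\chi(l,l')\,ab .$$
With this product $\clq_0$ becomes the Hopf $*$-algebra of the Rieffel--Wang deformation $\clq_\tJ$, where $\tJ=-J\oplus J$. The coalgebra structure, the involution, the Haar functional and $\varpi$ are unchanged, and the deformation by $-J$ is inverse to that by $J$. A comodule $*$-algebra over $\clq_0$, with its product twisted by $\chi$, is a comodule $*$-algebra over the deformed Hopf algebra for the same coaction map (see \cite{Wa} and \cite[Section 3]{BG}).

We say that an action $\alpha$ of $\clq$ on $\cla=C(X)_J$ {\it contains} $\beta$ if there is such a morphism $\varpi$ with $(\id\ot{\rm ev}_t\circ\varpi)\alpha=\beta_t$ on $\cla_0$ for all $t\in\IT^m$.

\begin{lmma}\label{untwist}
Let $\alpha$ be a faithful action of $\clq$ on $\cla=C(X)_J$ which contains $\beta$. Let $\clr$ be the reduced compact quantum group obtained from $\clq_0$ by the deformation by $-J$. Then $\alpha|_{\cla_0}$ extends to a faithful action of $\clr$ on $C(X)$, which is ergodic if $\alpha$ is.
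\end{lmma}
\pf
The space $\cla_0$ is spanned by weight vectors. With the pointwise product it is therefore a dense $*$-subalgebra $\clc$ of $C(X)$, on which $\clr_0$ coacts. The coefficients of this coaction are spanned by bihomogeneous elements, so they generate $\clr_0$. The fixed point algebra is $\cla^\alpha$, a $C^*$-algebra of elements of weight zero.

Let $X'$ be the space of all $*$-characters of $\clc$. The algebra $\clc$ is spanned by families $(a_i)$ with $\alpha(a_i)=\sum_ja_j\ot v_{ji}$ for a unitary representation $v$, and for these $\sum_ia_ia_i^*\in\cla^\alpha$. Hence each element of $\clc$ is bounded on $X'$. So $X'$ is compact, and it contains $X$ as a closed subset. For $x\in X'$ the $*$-homomorphism $(x\ot\id)\alpha:\clc\to\clr$ has commutative range, so it is contractive for the supremum norm on $X'$. Thus $\alpha$ extends to a faithful action of $\clr$ on $C(X')$.

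We claim that $X'=X$. The map $E=(\id\ot h)\alpha$ is the same on $\clc$ as on $\cla_0$. It is contractive for the norm $\|\cdot\|_J$, and it kills the nonzero weights. If $a\in\clc$ has weight zero part $a^0$, then for $x\in X'$,
$$|\mu_x(a)|=|x(Ea^0)|\leq\|Ea^0\|_J\leq\|a^0\|_J=\|a^0\|_{C(X)}\leq\|a\|_{C(X)} .$$
So $\mu_x$ is supported in $X$, and Lemma \ref{unit} gives $x\in O_x\subseteq X$. Finally, if $\alpha$ is ergodic then $E$ is scalar valued on $\clc$, hence on $C(X)$.
\qed

\begin{thm}\label{main}
Let $\beta$ be a continuous action of $\IT^m$ on a compact Hausdorff space $X$. Let $\alpha$ be a faithful action of a compact quantum group $\clq$ on $C(X)_J$ which contains $\beta$. Assume one of the following:\\
(a) $X$ is metrizable and has a dense open subset which is a connected topological manifold;\\
(b) $X$ is connected and $\alpha$ is ergodic.\\
Then there is a compact group $G$ of homeomorphisms of $X$, containing $\beta(\IT^m)$, such that
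$$\clq\cong C(G)_\tJ$$
and $\alpha$ is the deformation of the action of $G$. The Haar state of $\clq$ is faithful. In case (a), $G$ is a Lie group.
\end{thm}
\pf
By Lemma \ref{untwist} and Theorem \ref{rigid} or Theorem \ref{ergodic}, we have $\clr=C(G)$ for a compact group $G$ acting faithfully on $X$, which is a Lie group in case (a). The characters ${\rm ev}_t\circ\varpi$ are elements of $G$ acting as $\beta_t$. Deforming back, we identify $\clq_0$ with the Hopf $*$-algebra of $C(G)_\tJ$, and $\alpha|_{\cla_0}$ with the deformed coaction.

It remains to compare the $C^*$-norms. Conjugation by $\IT^m$ preserves $h$ and $\epsilon$. So the average $a\mapsto a^\natural$ over this action preserves $\epsilon$ and is contractive for the reduced norm of $\clq_0$. Its range is spanned by the elements of bidegree $(k,k)$, $k\in\IZ^m$, on which $\odot$ is the pointwise product. On this range the reduced norm, being $\lim_l h((a^*a)^l)^{1/2l}$, is the supremum norm on $G$. Hence
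$$|\epsilon(a)|=|\epsilon(a^\natural)|\leq\|a^\natural\|_{C(G)}\leq\|a\|_{\rm red}.$$
When the counit is bounded for the reduced norm, the universal and reduced norms coincide (\cite{BMT}). Thus $\clq$ and $C(G)_\tJ$ are both the reduced completion of $\clq_0$.
\qed

We now specialize to quantum isometry groups. Consider a spectral triple on a dense subalgebra of $C(X)_J$ satisfying the assumptions of \cite{G1}, as listed in the introduction of \cite{BG}. We need only the following facts from there. The eigenspaces $V_i$ of the Laplacian are finite dimensional and have dense span. The quantum group $QISO$ acts faithfully, by a unitary representation on each $V_i$, and it is universal among compact quantum groups whose actions preserve every $V_i$. If $\beta$ preserves the $V_i$, they are spanned by weight vectors and can be viewed as subspaces of $C(X)$.

\begin{crlre}\label{qiso}
Let $X$ be as in Theorem \ref{main}(a). For any such spectral triple on $C(X)_J$ whose eigenspaces are preserved by $\beta$, the group $G$ of all homeomorphisms of $X$ preserving every $V_i$ is a compact Lie group, and
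$$QISO(C(X)_J)\cong C(G)_\tJ .$$
\end{crlre}
\pf
The group $G$ is compact, since it is a closed group of automorphisms of $C(X)$ preserving finite dimensional subspaces with dense span. By universality, the action of $QISO$ contains $\beta$. Theorem \ref{main} gives $QISO\cong C(G')_\tJ$ for a compact Lie group $G'$ with $\beta(\IT^m)\subseteq G'\subseteq G$.

Take a $G$-invariant probability measure of full support on $X$. Composed with the projection onto weight zero, it is a faithful state on $C(X)_J$. This state is invariant under the deformed coaction on the $G$-finite functions. That coaction is therefore implemented by a unitary representation on the GNS space, and extends to an action of $C(G)_\tJ$ on $C(X)_J$ preserving the $V_i$. Universality gives a morphism $C(G')_\tJ\to C(G)_\tJ$ which matches the matrix coefficients of each $V_i$. These coefficients generate the deformed Hopf $*$-algebras, so this morphism is a left inverse of the restriction map $C(G)_0\to C(G')_0$. Hence $G'=G$.
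\qed

\begin{xmpl}
{\rm Condition (a) holds for all compact connected topological manifolds, with or without boundary, including those with no smooth structure. It also holds for compact connected orbifolds and irreducible complex projective varieties. For an isospectral deformation of a compact connected Riemannian manifold $M$, Corollary \ref{qiso} gives $C(ISO(M))_\tJ$, as is known from \cite{BG,GJ2}. In general it requires neither a spectral triple on the undeformed algebra nor any smoothness of $\beta$.}
\end{xmpl}

\begin{xmpl}
{\rm Let $X=\IT^m$ and let $\beta$ be the action by translations, so that $C(X)_J$ is a noncommutative torus. A compact connected Lie group acting faithfully on $\IT^m$ is a torus of dimension at most $m$ (\cite{CR}). So in Theorem \ref{main} the identity component of $G$ is the translation group, and $G$, which normalizes it, consists of affine maps. Thus every compact quantum group with a faithful action on a noncommutative torus containing the translations is
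$$C(\IT^m\rtimes F)_\tJ$$
for a finite subgroup $F$ of $GL_m(\IZ)$. The quantum isometry group with eight summands computed in \cite{BG} is the case where $m=2$ and $F$ is the symmetry group of the square.}
\end{xmpl}

\begin{rmrk}
{\rm The assumption that $\alpha$ contains $\beta$ is what allows us to undo the deformation. We leave open the problem of describing the compact quantum groups which act faithfully and ergodically on an irrational rotation algebra without containing the translations.}
\end{rmrk}

\end{document}
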